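\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\swapnumbers
\newtheorem{theorem}[subsubsection]{Theorem}
\newtheorem{proposition}[subsubsection]{Proposition}
\newtheorem{lemma}[subsubsection]{Lemma}
\newtheorem{corollary}[subsubsection]{Corollary}
\newtheorem*{theorem*}{Theorem}
\numberwithin{equation}{section}
\newcommand{\SO}{\operatorname{SO}}
\newcommand{\Sp}{\operatorname{Sp}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\Kl}{\operatorname{Kl}}
\newcommand{\cS}{\mathcal S}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cU}{\mathcal U}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cW}{\mathcal W}
\newcommand{\cE}{\mathcal E}
\newcommand{\uu}{\mathbf u}
\newcommand{\tp}{{}^t\!}
\newcommand{\ip}[1]{\langle #1\rangle}

\begin{document}
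\title[Nonstandard matching for Bessel periods]{Nonstandard matching between Bessel periods and the Kuznetsov formula of $\SO_{2n+1}$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every $n$ and every local field of characteristic zero, we compare the relative trace formula for Bessel periods on $\SO_{2n+1}\times\SO_2$ with the Kuznetsov formula of $\SO_{2n+1}$ with nonstandard test functions. The torus is either arbitrary, with the trivial character, or split, with arbitrary unitary characters. An explicit operator, made of $2n$ one-dimensional Fourier transforms, is an isomorphism between the two spaces of orbital integrals. In odd residue characteristic it satisfies the fundamental lemma for the whole Hecke algebra. The case $n=1$ is a theorem of Sakellaridis. As a consequence, Jacquet's orbit-by-orbit comparison of split and nonsplit toric periods extends to all $n$.
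\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{} In \cite{S1}, Sakellaridis compared Jacquet's relative trace formula for a torus in $\operatorname{PGL}_2$ with a Kuznetsov formula whose test functions encode $L(\pi,\frac12)L(\pi\otimes\eta,\frac12)$. Two Fourier transforms and an inversion carry one space of orbital integrals onto the other, compatibly with the Hecke algebra. He raised the question of such comparisons in higher rank.

The matching has since been extended to the split affine homogeneous spherical varieties of rank one \cite{S2}. Gan and Wan related it to the theta correspondence \cite{GW}, and Li proved the fundamental lemma for the classical types \cite{Li}. In these results, orbital integrals are functions of one variable. We prove the matching and the fundamental lemma for the split group $G=\SO_{2n+1}$, for every $n$. The toric period becomes the Bessel period, and orbital integrals are functions of $n$ variables.

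\subsection{} Let $F$ be a local field of characteristic zero. We treat two cases, each with a pair of characters $(\mu_1,\mu_2)$ of $F^\times$.
\begin{enumerate}
\item[(A)] Fix a quadratic \'etale algebra $E$, with character $\eta$, and an integer $s\ge0$. Let $V$ run over the quadratic spaces of dimension $2n+2s+1$ such that $V\oplus\ip{-1}$ has discriminant algebra $E$. Let $X$ be the quotient of $\SO(V)$ by the Bessel subgroup with reductive part $\SO_{2s+2}$. Put $(\mu_1,\mu_2)=(\eta,|\cdot|^s)$. The main case is $s=0$, where $\SO_2$ is the norm one torus of $E$.
\item[(B)] Take $s=0$ and $E$ split, and twist the two factors of $X\times X$ by arbitrary unitary characters $\mu_1,\mu_2$ of $\SO_2=F^\times$.
\end{enumerate}
Let $\cS(\cZ)$ be the space of orbital integrals of Schwartz sections on $X\times X$, summed over $V$ (section \ref{sec:Bessel}). Let $\cS(\cW)$ be the space of Kuznetsov orbital integrals on $G$ of sections with the asymptotic behavior attached to
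\[L(\pi\otimes\mu_1,\tfrac12)\,L(\pi\otimes\mu_2,\tfrac12)\]
(section \ref{sec:Kuz}). Both consist of densely defined functions on $F^n$. Put
\begin{gather*}
\cF f(b)=\int f(t)\,\psi\Big(-\sum_{i=1}^nt_ib_i-\sum_{i=1}^{n-1}\frac1{t_ib_{i+1}}\Big)\,dt_n\cdots dt_1,\\
\iota f(t)=|t_1\cdots t_n|^{-1}f(t_1^{-1},\dots,t_n^{-1}).
\end{gather*}
The operator $\cF$, which is due to Jacquet \cite{J3}, consists of $n$ successive Fourier transforms separated by multiplications by phases. It is therefore unitary on $L^2(F^n)$, and we always understand it in this sense. Let a character $\mu$ act as multiplication by $\mu(t_1\cdots t_n)$, and define
\[\cG=\mu_1\circ\cF\circ\mu_1\mu_2^{-1}\circ\iota\circ\cF .\]

\begin{theorem*}[``Matching'' \ref{matching}]
In both cases, $\cG$ is an isomorphism $\cS(\cZ)\to\cS(\cW)$.
\end{theorem*}

For unramified data in odd residue characteristic there are basic vectors $f^0_\cZ$, $f^0_\cW$ and a homomorphism $h\mapsto h^*$ from the spherical Hecke algebra of $\SO(V)$ to that of $G$ (\S\ref{ssbasic}). It is the identity when $s=0$.

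\begin{theorem*}[``Fundamental Lemma'' \ref{FL}]
For every $h$,
\[\cG(h\star f^0_\cZ)=\prod_{i=1}^n\frac{\zeta_F(2i)}{\zeta_F(2s+2i)}\cdot h^*\star f^0_\cW .\]
\end{theorem*}

Case (A) with $n=1$, $s=0$ is the comparison of \cite{S1}. Our coordinate has the opposite sign, and the factor $|\bullet|$ of \cite{S1} is absorbed in our orbital integrals. Our operator also has an outer factor $\eta$, which preserves $\cS(\cW)$; omitting it would twist $h^*$ by $\eta$.

\subsection{} Case (A) with $s=0$ and case (B) with the pair $(\eta,1)$ have the same operator and the same target. Their orbital integrals therefore match orbit by orbit, compatibly with the Hecke algebra (Corollary \ref{FS}). For $n=1$ this is Jacquet's comparison \cite{J1}. For $n=2$ it is the first comparison proposed by Furusawa and Shalika, with trivial central character, whose fundamental lemma was proved in \cite{FS,FMS}.

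\subsection{} In case (A) we pass to Kloosterman integrals on the metaplectic group, then to mixed Bessel--Whittaker integrals on $G$, and then to $\cS(\cW)$. This is the route taken in rank one by Li \cite{Li}. The first step rests on the known relation between Bessel and Whittaker models under the theta correspondence \cite{Fu,GZ,GWa}. The second is an identity of the kind found by Jacquet \cite{J2} and by Mao and Rallis \cite{MR}. The third is unfolding, as in \cite{S1,SV}.

Two difficulties appear for $n>1$. First, we have no list of the germs of orbital integrals. We show instead that two different theta lifts have the same image (Propositions \ref{mixed} and \ref{theta}). Second, the integrals expressing $\cG$ do not converge absolutely. We compute them only for regularly supported data, and reach all data through a Parseval formula (Proposition \ref{parseval}).

We do not treat nontrivial characters of a nonsplit torus, fields of positive characteristic, or the fundamental lemma in residue characteristic $2$.

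\subsection{Notation}
\begin{itemize}
\item $\psi$ is a nontrivial character of $F$, and $F$ has the self-dual measure. Inner products are linear in the first variable.
\item $M_n$ is the space of $n\times n$ matrices, $T\subset\GL_n$ the diagonal torus, $N_0$ the upper unipotent group, and $\theta(u)=\psi(\sum u_{i,i+1})$. We write $\mu(a)$ for $\mu(\det a)$.
\item $T^+=F\times(F^\times)^{n-1}\supset T$, $J(t)=\prod|t_i|^{n-i}$ and $J^*(t)=\prod|t_i|^{i-1}$.
\item $\cS$ denotes Schwartz spaces. For nonarchimedean $F$, functions in them are locally constant and compactly supported. Conditions on derivatives then mean invariance under an open subgroup, and integration by parts means averaging over it.
\item For archimedean $F$, the \emph{span} of a continuous multilinear map means the image of the completed projective tensor product. Surjections of Fr\'echet spaces remain surjective under this product. We check identities on pure tensors.
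\end{itemize}

\section{A baby case.}

\subsection{Fourier transform on matrices} For a function $p$ on $M_n$ and $t,b\in T$, put $\hat p(B)=\int p(M)\psi(-\tr\tp BM)\,dM$ and
\begin{align*}
\Omega p(t)&=J(t)\int_{N_0^2}p(\tp u_1tu_2)\,\theta(u_1u_2^{-1})\,du,\\
\Omega^*p(b)&=J^*(b)\int_{N_0^2}p(u_1b\,\tp u_2)\,\theta(u_1^{-1}u_2)\,du.
\end{align*}
On $M_n^\circ=\tp N_0TN_0$ we have $dM=J(t)^2du_1\,dt\,du_2$. Since $JJ^*=|\det|^{n-1}$,
\begin{equation}\label{inv}
p(A)=|\det A|^{-n}p_1(\tp A^{-1})\quad\text{implies}\quad\Omega p=\iota\,\Omega^*p_1 .
\end{equation}

\begin{lemma}[Jacquet \cite{J3}]\label{jacquet}
For $p\in C_c^\infty(M_n^\circ)$ we have $\Omega^*\hat p=\cF\,\Omega p$.
\end{lemma}

\begin{proof}
The integral $\Omega^*\hat p(b)$ converges absolutely. Insert a smooth cutoff in the entries of $u_1,u_2$, dilated so that it tends to $1$. Write $M=\tp v_1tv_2$ in the integral for $\hat p$, and replace $u_i$ by $v_i^{-1}u_i$, an affine change of the entries. This produces the factor $\theta(v_1v_2^{-1})$ and the cut-off integral of
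\[\psi\Big(-\sum_it_ib_i-\sum_{i<j}t_ib_j(u_1)_{ij}(u_2)_{ij}\Big)\theta(u_1^{-1}u_2).\]
The Fourier transform of $\psi(-cxy)$ is $|c|^{-1}\psi(xy/c)$. By Parseval's formula, the cut-off integral tends to $J(t)^{-1}J^*(b)^{-1}$ times the kernel of $\cF$, uniformly for $(v_1,t,v_2)$ in compact sets.
\end{proof}

\subsection{Unipotent averages} Let $\mathfrak b$ be the space of upper triangular matrices. For $\phi\in\cS(\mathfrak b)$, let $k_\phi\in\cS(F^{2n-1})$ be obtained by Fourier transform in the entries $(i,i+1)$ and integration over the higher entries. The map $\phi\mapsto k_\phi$ is continuous and onto. Scaling the entries of $u$ gives, for $t,t'\in T$ and the appropriate sign in the Fourier transform,
\begin{equation}\label{toric}
\int_{N_0}\phi(t'^{-1}ut)\theta^{\pm1}(u)\,du=\frac{J(t')}{J^*(t)}\,
k_\phi\Big(\frac{t_1}{t_1'},\frac{t_1'}{t_2},\frac{t_2}{t_2'},\dots,\frac{t_{n-1}'}{t_n},\frac{t_n}{t_n'}\Big).
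\end{equation}
For $t'=1$ this is a Schwartz function of $t\in T^+$.

Let $L$ be a vector space of dimension at least $n$. We view $v\in L^n$ as a row of vectors, so that $M_n$ acts on the right. Let $L^n_\circ$ be the open set where $v_1,\dots,v_{n-1}$ are independent. For $\phi\in\cS(L^n)$ and $v\in L^n_\circ$, put
\[\phi^\flat(v)=\int_{N_0}\phi(vu)\theta^{-1}(u)\,du.\]

\begin{lemma}\label{frames}
The map $\phi\mapsto\phi^\flat$ is continuous with values in the Schwartz sections over $L^n_\circ/N_0$. In particular $\phi^\flat=\phi_\circ^\flat$ for some $\phi_\circ\in\cS(L^n_\circ)$. Moreover,
\begin{equation}\label{flatip}
\int_{N_0}\int_{L^n}\phi_1(vu)\overline{\phi_2(v)}\,\theta^{-1}(u)\,dv\,du=\ip{\phi_1^\flat,\phi_2^\flat},
\end{equation}
with absolute convergence.
\end{lemma}

\begin{proof}
Fix a basis $(e_i)$ of $L$. Modulo $N_0$ and a maximal compact subgroup of $\GL(L)$, we have $v=(a_1e_1,\dots,a_ne_n)$ with $a\in(F^\times)^{n-1}\times F$. By \eqref{toric}, $\phi^\flat(v)$ is $J(a)^{-1}$ times a Schwartz function of $(a_1,a_1^{-1},\dots,a_{n-1},a_{n-1}^{-1},a_n)$. Hence it decays rapidly. So do its derivatives, because $\GL(L)$ and the translations of $v_n$ act transitively on $L_\circ^n$, commute with $N_0$ and preserve $\cS(L^n)$. Since $L^n_\circ$ is a Zariski locally trivial $N_0$-bundle, every Schwartz section is an average.

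The unitary matrix coefficient of $|\phi_1|,|\phi_2|$ on $\GL_n$ is $O(\prod\min(|t_i|,|t_i|^{-1})^{n/2})$ in Cartan coordinates. It has the decay of a Harish-Chandra Schwartz function, so it is integrable over $N_0$. This gives \eqref{flatip}.
\end{proof}

\section{The Bessel quotient.}\label{sec:Bessel}

\subsection{Case (A)} For a tuple $v$ of vectors in $V$, let $Q(v)=(\frac12(v_i,v_j))_{ij}$. The line $\ip c$ has the form $\frac12(x,x)=cx^2$. Put $y_0=(0,\dots,0,\frac12)$, $S=\tp y_0y_0$, and
\[\tilde X=\{v\in V^n_\circ:Q(v)=S\},\qquad X=\tilde X/N_0.\]
The tuples in $\tilde X$ are independent, so $Q$ is submersive along $\tilde X$. If $X$ is not empty, it is homogeneous under $\SO(V)$, and the stabilizers are the Bessel subgroups. Let $\cS(X)$ be the space of Schwartz sections $\Phi$ with $\Phi(vu)=\theta(u)\Phi(v)$. By Lemma \ref{frames}, it consists of the restrictions of the $\phi^\flat$, $\phi\in\cS(V^n)$.

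Give $V$ the self-dual measure, and give the space of the $Q(v)$ the measure dual to that of $\Sym_n$ under $\psi(\tr zQ)$. Fibers of submersions carry the quotient measures.

Put $\epsilon=(-1)^n/2$. Call $\xi\in T$ \emph{regular} if $\xi_n\ne-2\epsilon$, and let
\[C_\xi=\{(v,v')\in\tilde X\times\tilde X:((v_i,v_j'))_{ij}=\operatorname{diag}(\xi_1,\dots,\xi_{n-1},\xi_n+\epsilon)\}.\]
For regular $\xi$ these $2n$ vectors span a nondegenerate space. By Witt's theorem, $C_\xi$ is empty or a single closed $\SO(V)$-orbit. Define
\[O(\Phi_1,\Phi_2)(\xi)=J(\xi)\int_{C_\xi}\Phi_1(v')\overline{\Phi_2(v)},\]
and let $\cS(\cZ)$ be the sum over $V$ of the spans of these functions. When $s=0$, the measure on $C_\xi$ is a Haar measure on $\SO(V)$ independent of $\xi$, because $\GL_{2n}$ scales the volume forms of $V^{2n}$ and $\Sym_{2n}$ by the same character.

\subsection{The split group} Let $G=\SO(V_0)$, where $V_0$ is the sum of $\ip1$ and $n$ hyperbolic planes, and let $X_0$ be the corresponding $X$. Write $v\in V_0^n$ as $(A,y,B)$, with $A,B\in M_n$ and $y$ a row, so that $Q(v)=\tp yy+\frac12(\tp AB+\tp BA)$. The group $G$ contains the elements
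\begin{align*}
m(a)(A,y,B)&=(aA,\;y,\;\tp a^{-1}B),\\
\uu(r,z)(A,y,B)&=(A+2ry+(z-r\,\tp r)B,\;y-\tp rB,\;B),\\
w(A,y,B)&=(-B,\;(-1)^ny,\;-A),
\end{align*}
where $a\in\GL_n$, $r$ is a column and $z$ is skew-symmetric. The $\uu(r,z)$ form the unipotent radical $U$ of the parabolic subgroup $P=m(\GL_n)U$.

\subsection{Case (B)} For unitary $\mu$, let $I_\mu$ be the space of smooth maps $\varphi:G\to\cS(M_n)$ such that
\begin{equation}\label{Imu}
\varphi(m(a)g,A)=\mu(a)\varphi(g,a^{-1}A),\qquad\varphi(\uu(r,z)g,A)=\varphi(g,A-2ry_0).
\end{equation}
These are sections over an affine bundle $\mathbf X\to P\backslash G$. It has an invariant measure, equal to $d\uu\,dA$ in the coordinates $(w\uu,A)$.

The map $(g,A)\mapsto g^{-1}(A,y_0,0)$ identifies $\tilde X_0$ with the part of $\mathbf X$ where the first $n-1$ columns of $A$ are independent. Indeed, two maximal isotropic subspaces of $v_n^\perp$ contain $v_1,\dots,v_{n-1}$, and the sign of $y_0$ selects one. By Lemma \ref{frames}, applied in the variable $A$, the $\varphi^\flat$ form the space $\cS(X_0,\mu)$ of Schwartz sections twisted by the character $\mu$ of $\SO_2$.

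For $\Phi_1\in\cS(X_0,\mu_1)$, $\Phi_2\in\cS(X_0,\bar\mu_2)$ and regular $\xi$, put
\[O(\Phi_1,\Phi_2)(\xi)=J(\xi)\int_G\Phi_1(wg,-1)\overline{\Phi_2(g,\xi)}\,dg .\]
This is again an integral over $C_\xi$. Let $\cS(\cZ)$ be the span of these functions.

\section{The Kuznetsov quotient with nonstandard sections.}\label{sec:Kuz}

\subsection{Two groups} Let $G'$ be the metaplectic extension of $\Sp_{2n}$ by the eighth roots of unity. Functions on $G'$ are genuine, and integrals are taken modulo these roots of unity. For $V$ as in (A), put $\chi=\eta|\cdot|^s$. The usual generators have lifts $m'(a)$, $\uu'(z)$ ($z\in\Sym_n$), $w'$, independent of $V$, which act in the Weil representation $\omega$ of $\SO(V)\times G'$ on $\cS(V^n)$ by
\begin{gather*}
m'(a)\phi(v)=\chi(a)|\det a|^{n+\frac12}\phi(va),\qquad\uu'(z)\phi(v)=\psi(\tr zQ(v))\phi(v),\\
w'\phi(v)=\gamma_V\int\phi(v')\psi\Big(-\sum(v_i,v_i')\Big)dv'.
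\end{gather*}
Here $\gamma_V$ is a root of unity, and $\SO(V)$ acts geometrically \cite{MVW}. For $V_0$ the formulas hold with $\chi=1$ and $\gamma_{V_0}=1$.

In this section $H$ is $G$ or $G'$, and we drop the primes. Let $N=m(N_0)U$, and put
\begin{align*}
\kappa&=n,&\psi_N(m(u)\uu(r,z))&=\theta(u)^{-1}\psi(r_n)&&\text{for }G,\\
\kappa&=n+\tfrac12,&\psi_N(m(u)\uu(z))&=\theta(u)\psi(\tr zS)&&\text{for }G'.
\end{align*}
The modular character $\delta$ of the Borel subgroup satisfies $\delta^{\frac12}|\det|^{\frac12}=|\det|^\kappa/J^*$. We normalize the Haar measure to be $\delta(b)^{-1}|\det b|^{-1}d\nu_1\,db\,d\nu_2$ at $\nu_1m(b)w\nu_2$. Equivalently, it is $|\det a|^{-2\kappa}d\uu_1\,da\,d\uu_2$ at $\uu_1m(a)w\uu_2$.

Let $\Xi$ be the Harish-Chandra function, $\sigma\ge1$ a logarithmic norm, and $K$ a good maximal compact subgroup. Put $\Xi_d=\Xi\sigma^{-d}$ and $\Theta_d(\nu m(t)k)=\delta^{\frac12}(t)\sigma(t)^{-d}$. For large $d$, and some $d'$ tending to infinity with $d$,
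\begin{gather}
\int_N\Xi_d(\nu g)\,d\nu\ll\Theta_{d'}(g),\qquad\int_N\Theta_d(w\nu g)\,d\nu\ll\Theta_{-d}(g),\label{E1}\\
\Xi_d*\Xi_d\ll\Xi_{d'},\qquad\int_H\Xi_d(xgy)\Xi_d(g)\,dg\ll\Xi(x)\Xi(y),\label{E2}\\
\int_{[N,N]}\Xi(\nu)\,d\nu<\infty.\label{E3}
\end{gather}
The first two lines are Harish-Chandra's estimates \cite{Wa,Wal}. For \eqref{E3} see \cite[\S6.3]{SV} and \cite[Appendix B.3]{BP}.

\subsection{Nonstandard sections} Let $\mu$ be a character with $|\mu|=|\cdot|^a$, $a\ge0$. Define $\cS_\mu$ as the space of functions $\Psi$ on $H$ such that $\Psi(\nu g)=\psi_N(\nu)\Psi(g)$ and
\[\Psi(m(t)g)=\mu(t_1)|t_1|^\kappa\,\alpha(t,g),\]
where $g\mapsto\alpha(\cdot,g)$ is a smooth map $H\to\cS(T^+)$. We write $\cS'_\mu$ when $H=G'$. These sections are of Schwartz type except as $t_1\to0$, and they are $O(\Theta_d)$ for every $d$.

Call $\Psi$ \emph{elementary} if it vanishes off the open Bruhat cell and $\alpha(t,w\nu)$ has compact support in $\nu\in N$. A partition of unity on the flag variety writes each element of $\cS_\mu$ as a finite sum of right translates of elementary ones.

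Write $f^N(g)=\int_Nf(\nu g)\psi_N^{-1}(\nu)\,d\nu$. An elementary $\Psi$ equals $f^N$ for
\begin{equation}\label{lift}
f(\nu_1m(t)w\nu_2)=\beta(\nu_1)\Psi(m(t)w\nu_2),\qquad\beta\in C_c^\infty(N),\quad\textstyle\int\beta\psi_N^{-1}=1.
\end{equation}
This $f$ and its left $T$-derivatives are $O(\Xi_d)$ for every $d$. The map $(u_1,t,u_2)\mapsto u_1t\,\tp u_2$ is an open immersion $N_0\times T^+\times N_0\to M_n$. Hence
\begin{equation}\label{lift2}
f(\uu_1m(a)w\uu_2)=\mu(a)|\det a|^\kappa\tilde f(\uu_1,a,\uu_2),\qquad\tilde f\in\cS(U\times M_n\times U),
\end{equation}
with compact support in $\uu_1,\uu_2$.

\subsection{Orbital integrals} For $b\in T$ define
\begin{align*}
O(\Psi_1,\Psi_2)(b)&=\frac{J^*(b)}{|\det b|^\kappa}\int_H\Psi_1(m(b)wg)\overline{\Psi_2(g)}\,dg,\\
\Kl\Psi(b)&=\frac{J^*(b)}{|\det b|^\kappa}\int_N\Psi(m(b)w\nu)\psi_N^{-1}(\nu)\,d\nu .
\end{align*}
Both converge absolutely by \eqref{E1}. We let $\cS(\cW)$ be the span of $O(\cS_{\mu_1},\cS_{\bar\mu_2})$, for $H=G$.

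For a function $f$ on $H$, write $\Kl f=\Kl(f^N)$. Then $O(f_1^N,f_2^N)=\Kl(f_1*f_2^*)$, where $f^*(g)=\overline{f(g^{-1})}$.

\subsection{Inner products} Let $\cE$ be the space of functions on the open cell which, with all their derivatives under $T\times T$, are $O(\Xi_d)$ for every $d$. For sections $\Sigma,\Sigma'$ on a product of two $H$-spaces, put
\[[\Sigma,\Sigma']=\int_H\ip{g\Sigma,\Sigma'}\,dg,\]
with $H$ acting diagonally. We regard each $O$ as a linear function of a tensor such as $\Sigma=\Psi_1\otimes\overline{\Psi_2}$.

\begin{proposition}\label{parseval}
\begin{enumerate}
\item $\Kl$ maps $\cE$ continuously to $L^2(F^n)$.
\item Let $f,f'\in\cE$. If $c(\nu_1,\nu_2)=\int_Hf(\nu_1g\nu_2)\overline{f'(g)}\,dg$ is integrable on $N^2$, then
\[\int_{N^2}c(\nu_1,\nu_2)\psi_N^{-1}(\nu_1\nu_2)\,d\nu=\ip{\Kl f,\Kl f'}.\]
\item If $\Sigma,\Sigma'$ are tensors of nonstandard sections, then $[\Sigma,\Sigma']=\ip{O(\Sigma),O(\Sigma')}$.
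\end{enumerate}
\end{proposition}

\begin{proof}
We regularize by averaging over the torus, following \cite[\S6.3]{SV}. Fix $\beta\ge0$ in $C_c^\infty(T^2)$ with integral $1$. For $\tau=(\tau_1,\tau_2)\in m(T)^2$, let $f^\tau(g)=f(\tau_1g\tau_2^{-1})$. For $\nu\in N^2$, let ${}^\tau\nu=\tau\nu\tau^{-1}$ and $\psi_N(\nu)=\psi_N(\nu_1\nu_2)$. Set
\[R(g,\nu)=\int\beta(\tau)\delta(\tau_1\tau_2)\,f^\tau(\nu_1g\nu_2)\overline{f'^\tau(g)}\,\psi_N^{-1}({}^\tau\nu)\,d\tau .\]
The simple roots are local coordinates on $T$. Integration by parts therefore gives
\[|R(g,\nu)|\le\rho(\nu)\,\Xi_d(\nu_1g\nu_2)\,\Xi_d(g),\]
where $\rho$ decays faster than any prescribed power on $(N/[N,N])^2$. Translation by $x$ changes $\Xi$ by a factor polynomial in $x$. So \eqref{E2} and \eqref{E3} show that $R$ is integrable on $H\times N^2$, with a bound continuous in $f,f'$. We compute its integral in three ways.

Integrate first over $\nu$ and over the unipotent coordinates of $g\in Nm(b)wN$. For fixed $b$ this commutes with the $\tau$-integral, by \eqref{E1}. The result is
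\[\int_{F^n}\int\beta(\tau)\,|\det\tau_1\tau_2|\,\Kl f(\tau_1\tau_2b)\overline{\Kl f'(\tau_1\tau_2b)}\,d\tau\,db .\]
For $f=f'$ this is $\|\Kl f\|^2$, by positivity. This proves (1), and shows that $\int R=\ip{\Kl f,\Kl f'}$ in general.

Integrating first over $g$ gives $\int\beta(\tau)\delta(\tau_1\tau_2)(c\psi_N^{-1})({}^\tau\nu)\,d\tau$. If $c$ is integrable, the integral of this over $\nu$ is $\int c\psi_N^{-1}$. This proves (2).

For (3), lift the four sections by \eqref{lift}, and take $f=f_1*f_2^*$, $f'=f_1'*f_2'^*$. Then $c=\int_Hc_g\,dg$, where
\[c_g(\nu)=\ip{f_1(\nu_1\cdot g),f_1'}\,\overline{\ip{f_2(\nu_2^{-1}\cdot g),f_2'}}.\]
Perform the integration by parts inside the convolution integrals. The resulting majorant is still integrable, because $\Xi_d*\Xi_d\ll\Xi_{d'}$. So the integral over this new variable $g$ may be taken last. Each $c_g$ is integrable by \eqref{E1}, and $\int c_g\psi_N^{-1}=\ip{g\Sigma,\Sigma'}$. Hence $\int R=[\Sigma,\Sigma']$.
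\end{proof}

\section{Unfolding and theta lifts.}

\subsection{Unfolding} For $\varphi\in I_\mu$ let $\check\varphi(g,C)=\int\varphi(g,A)\psi(\tr\tp CA)\,dA$. By \eqref{Imu},
\begin{equation}\label{check}
\check\varphi(m(a)g,C)=\mu(a)|\det a|^n\check\varphi(g,\tp aC),\qquad\check\varphi(\uu(r,z)g,1)=\psi(r_n)\check\varphi(g,1).
\end{equation}
For $\Phi=\varphi^\flat$, put
\[\cU\Phi(g)=\int_{N_0}\check\varphi(m(u)g,1)\,\theta(u)\,du .\]
For a nonstandard section $\Psi$ on $G$, define the mixed orbital integral
\[O(\Phi,\Psi)(t)=J(t)\int_G\Phi(wg,-t)\overline{\Psi(g)}\,dg .\]
The integral of absolute values is locally integrable in $t\in T$. Indeed, for $g=m(u)\uu(r,z)m(a)k$, the proof of Lemma \ref{frames} bounds $|\Phi(g,-t)|$ by a rapidly decreasing function of
\[(t_1/a_1,\dots,t_{n-1}/a_{n-1},(t_n+r_n)/a_n)\in(F^\times)^{n-1}\times F.\]
Its integral over a compact set of $t$ is $O(\min(1,|a_n|))$, with rapid decay in the other $a_i$. Thus it is $O(\Theta_d(g))$, and \eqref{E1} applies.

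\begin{proposition}\label{unfold}
Let $\mu,\mu_1,\mu_2$ be unitary, $\Phi_1\in\cS(X_0,\mu_1)$ and $\Phi_2\in\cS(X_0,\bar\mu_2)$. Let $\Psi$ be any nonstandard section on $G$.
\begin{enumerate}
\item $\cU$ is a $G$-equivariant isometric bijection $\cS(X_0,\mu)\to\cS_\mu$.
\item $O(\Phi_1,\Psi)\in L^2$, and $O(\cU\Phi_1,\Psi)=\mu_1\cF\,O(\Phi_1,\Psi)$.
\item $O(\Phi_1,\Phi_2)\in L^2$, and $O(\Phi_1,\cU\Phi_2)=\mu_1\mu_2^{-1}\iota\cF\,O(\Phi_1,\Phi_2)$.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) By \eqref{check} and \eqref{toric}, $\cU\Phi\in\cS_\mu$. The function $\check\varphi(w\uu,C)$ can be any Schwartz function with compact support in $\uu$. By \eqref{lift2}, every elementary section is therefore attained. The Fourier transform turns right translation by $u$ into right translation by $\tp u^{-1}$. So Plancherel's formula on $M_n$, with \eqref{flatip} and its analog for $\tp N_0$, gives $\|\cU\Phi\|=\|\Phi\|$. In particular $\cU$ is well defined and injective.

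(2) The map $(g,A)\mapsto((wg,-A),Ug)$ is a measure-preserving open embedding $G\times M_n\to\mathbf X\times U\backslash G$. Take a smooth section with compact support in $G\times M_n^\circ$. Let $p(A)$ be its integral over $G$, and let $\Sigma'$ be its twisted average over $N_0^2$, a section on $X_0\times N\backslash G$.

By \eqref{Imu}, $O(\Sigma')=\Omega p$. The Fourier transform in the first factor replaces $p$ by $\hat p$. So \eqref{check} and Lemma \ref{jacquet} give
\[O((\cU\otimes1)\Sigma')=\mu_1\Omega^*\hat p=\mu_1\cF\,\Omega p .\]
Let $\Sigma=\Phi_1\otimes\overline\Psi$. Using Fubini's theorem, then (1), then Proposition \ref{parseval}(3), we get
\[\ip{O(\Sigma),\Omega p}=[\Sigma,\Sigma']=[(\cU\otimes1)\Sigma,(\cU\otimes1)\Sigma']=\ip{O(\cU\Phi_1,\Psi),\mu_1\cF\,\Omega p}.\]
Since $\Omega p$ is arbitrary in $C_c^\infty(T)$ and $\mu_1\cF$ is unitary, (2) follows. As a consequence, Proposition \ref{parseval}(3) also holds for mixed tensors.

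(3) Now use the measure-preserving open embedding $(g,M)\mapsto((wg,-1),(g,\tp M))$ into $\mathbf X\times\mathbf X$. Take a section with compact support, lying over the part of $M_n^\circ$ whose $T$-component is regular. Let $p_1(M)$ be its integral over $G$, and $\Sigma'$ its twisted average. Then $O(\Sigma')=\Omega p_1$.

After Fourier transform in the second factor, the integral over $G$ at $((wg,-1),(g,\tp B))$ is $\hat p_1(B)$. Substitute $g\mapsto m(B)^{-1}g$ and use \eqref{Imu} and \eqref{check}. The integral at $((wg,-A),(g,1))$ is then
\[\mu_1\mu_2^{-1}(A)\,|\det A|^{-n}\,\hat p_1(\tp A^{-1}).\]
By \eqref{inv} and Lemma \ref{jacquet}, the formula in (3) holds for $\Sigma'$. Pairing $\Phi_1\otimes\overline{\Phi_2}$ with $\Sigma'$ as in (2) proves it in general.
\end{proof}

\subsection{The theta lift from Whittaker sections} Put $e(b)=\psi(\epsilon b_n)$. For $\phi\in\cS(V_0^n)$ and $\Psi\in\cS_\chi$, define functions of $g\in G$ and $g'\in G'$ by
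\[W_\phi(g,g')=\cU\big((g'\phi)^\flat\big)(g),\qquad\vartheta(\phi,\Psi)(g')=\int_{N\backslash G}W_\phi(g,g')\overline{\Psi(g)}\,dg .\]
They transform by $\psi_{N'}$ under $N'$.

\begin{proposition}\label{mixed}
\begin{enumerate}
\item The functions $\vartheta(\phi,\Psi)$ span $\cS'_\chi$.
\item $e\cdot\Kl\vartheta(\phi,\Psi)=c_0\,\iota\,O(\phi^\flat,\Psi)$, where $c_0$ is a power of $|2|$.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) Let $\check\phi(C,y,B)$ be the Fourier transform in $A$, as above. By \eqref{toric},
\begin{align}
W_\phi(m(t),m'(t'))&=|\det t|^n|\det t'|^{\frac12}\int_{N_0}\check\phi(t\,\tp u\,t'^{-1},y_0t',0)\theta(u)\,du\notag\\
&=|\det t|^n|\det t'|^{\frac12}\frac{J(t')}{J^*(t)}\,k_\phi\Big(\frac{t_1}{t_1'},\frac{t_1'}{t_2},\dots,\frac{t_n}{t_n'},t_n'\Big),\label{W}
\end{align}
with $k_\phi\in\cS(F^{2n})$ depending continuously on $\phi$.

Since $\vartheta(g\phi,g\Psi)=\vartheta(\phi,\Psi)$, we may take $\Psi$ elementary. Put $\phi_t=\int_N\overline{\alpha(t,w\nu)}\,w\nu\phi\,d\nu$. In the span, $(\phi_t)$ is an arbitrary element of $\cS(T^+\times V_0^n)$, because multiplication by $\omega(w\nu)$ is an automorphism of $C_c^\infty(N,\cS(V_0^n))$. Substitute $t_1=rt_1'$. Up to characters of $t_i,t_i'$ ($i\ge2$) in the integrand, $\vartheta(\phi,\Psi)(m'(t')g')$ equals $\chi(t_1')|t_1'|^{n+\frac12}$ times
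\begin{equation}\label{lifted}
\int\chi(r)\,k_{g'\phi_t}\Big(r,\frac{t_1'}{t_2},\frac{t_2}{t_2'},\dots,\frac{t_n}{t_n'},t_n'\Big)\,dr\,dt_2\cdots dt_n .
\end{equation}
The map sending $(r,t_2,\dots,t_n;t')$ to $t$ and the argument of $k$ is a closed immersion $T^+\times T^+\to T^+\times F^{2n}$. So \eqref{lifted} lies in $\cS(T^+)$, and $\vartheta(\phi,\Psi)\in\cS'_\chi$. The same computation with absolute values gives
\begin{equation}\label{absbound}
\int_{N\backslash G}|W_\phi(g,g')\Psi(g)|\,dg\ll\Theta_d(g').
\end{equation}

For the converse, regard the rows of $(C,B)$ as an $n$-tuple $x$ in the symplectic space $F^{2n}$, and $\check\phi(x)$ as a function of $y$. This is the mixed model of the Weil representation: $(g'\phi)\check{\ }(x)=\omega_0(g')\check\phi(g'^{-1}x)$, where $\omega_0$ is the Weil representation for $\ip1$. The tuples $(w'\nu')^{-1}(C,0)$, with $\nu'\in N'$ and $C$ invertible and lower triangular, form a smooth open subset of the variety of isotropic tuples, with coordinates $(\nu',C)$. We can therefore prescribe $(w'\nu'\phi_t)\check{\ }(C,y,0)$ as any Schwartz function of $(t,\nu',C,y)$ with compact support in $\nu'$, and make $\check\phi_t$ vanish on the other isotropic tuples.

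Then $\vartheta$ vanishes off the open cell. The function $k_{w'\nu'\phi_t}$ is an arbitrary Schwartz function on $N'\times T^+\times(F^\times\times F)^n$ with compact support in $N'$. Restriction to a closed submanifold and integration along a factor are surjective on Schwartz spaces. So \eqref{lifted} produces every elementary section. The span is stable under $G'$, which proves (1).

(2) We have $(w'\phi)\check{\ }(C,y_0b,0)=|2|^{n/2}\iint\phi(A,y,C)\psi(-b_ny_n)\,dA\,dy$. Hence
\[W_\phi(1,m'(b)w')=|2|^{\frac n2}|\det b|^{\frac12}\iiint\phi(A,y,\tp ub^{-1})\,\psi(-b_ny_n)\,\theta(u)\,dA\,dy\,du .\]
Replace $\phi$ by $\uu'(z)\phi$ and integrate against $\psi(-\tr zS)$. Since $C=\tp ub^{-1}$ is invertible, $A\mapsto Q(A,y,C)$ is an affine surjection. Fourier inversion restricts the integral to $Q(A,y,C)=S$.

For fixed $C$, the solutions are the points $\uu(r,z)^{-1}w(-C,y_0,0)$, each occurring once. On them $b_ny_n=\epsilon b_n+r_n$. The quotient measure is $dr\,dz$ up to a power of $|2|$. Indeed, the substitutions $A\mapsto\tp CA$, $r\mapsto\tp rC$ and $z\mapsto\tp CzC$ contribute $|\det C|^{-n}$, $|\det C|$ and $|\det C|^{n-1}$.

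Integration over $m'(N_0)$ then replaces $\phi$ by $\phi^\flat$. Viewing $\phi^\flat$ as a function on $\mathbf X$, we obtain
\[e(b)\Kl\big(W_\phi(1,\cdot)\big)(b)=c_0\,|\det b|^{-1}J(b^{-1})\int_N\phi^\flat(w\nu,-b^{-1})\psi_N^{-1}(\nu)\,d\nu .\]
Apply this to $g\phi$ and integrate against $\overline{\Psi(g)}$ over $N\backslash G$. The interchange on the left is allowed by \eqref{absbound} and \eqref{E1}.
\end{proof}

\subsection{The theta lift from Bessel sections} Let $V$ be as in (A). The next lemma is a form of a known result on degenerate principal series, which goes back to Kudla and Rallis \cite{KR}.

\begin{lemma}\label{KR}
Every Schwartz function on $\Sym_{2n}$ is a sum over $V$ of push-forwards, under $Q$, of elements of $\cS(V^{2n})$.
\end{lemma}

\begin{proof}
Let $s=0$, and use the Weil representation in rank $2n$. The map $\phi\mapsto(g\mapsto g\phi(0))$ sends every $\cS(V^{2n})$ to the same representation $I$, unitarily induced from a character of the Siegel parabolic. The restriction of this section to the open cell $\Sym_{2n}$ is a constant times the Fourier transform of $Q_*\phi$. The Hilbert completion of $I$ is $L^2(\Sym_{2n})$.

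Each nondegenerate matrix is a regular value taken by $Q$ on some $V^{2n}$. So the push-forwards include all test functions on the nondegenerate locus, and the image of $\bigoplus\cS(V^{2n})$ is dense in $L^2$. Since $I$ is admissible, the image is all of $I$; in the archimedean case we use the Casselman--Wallach theorem \cite{Wal}. Finally, $I$ contains $\cS(\Sym_{2n})$.

For $s>0$, take $V=V_1\oplus V_2$, with $V_2$ a sum of $s$ hyperbolic planes. Given $D\in\cS(\Sym_{2n})$, choose $\beta\in C_c^\infty(V_2^{2n})$ with integral $1$. By the case $s=0$, the family $x\mapsto\beta(x)D(\cdot+Q(x))$ lifts to a Schwartz family in $\bigoplus\cS(V_1^{2n})$. This lift pushes forward to $D$.
\end{proof}

For $\phi\in\cS(V^n)$ and $\Phi\in\cS(X)$, put $\vartheta(\phi,\Phi)(g')=\ip{(g'\phi)^\flat,\Phi}_{L^2(X)}$.

\begin{proposition}\label{theta}
\begin{enumerate}
\item As $V$ varies, the functions $\vartheta(\phi,\Phi)$ span $\cS'_\chi$.
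\item $O(\phi^\flat,\Phi)\in L^2$, and $e\cdot\Kl\vartheta(\phi,\Phi)=\gamma_V\,\chi\cF\,O(\phi^\flat,\Phi)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Write $\Phi=\phi_2^\flat$ and $f(g')=\ip{g'\phi,\phi_2}$. In the Cartan decomposition, with $|t_1|\le\dots\le|t_n|\le1$,
\[|f(k_1m'(t)k_2)|\le|\det t|^{n+\frac12}\,\|k_2\phi\|_\infty\|k_1^{-1}\phi_2\|_1,\qquad\Xi(m'(t))\gg|\det t|^n .\]
Hence $f\in\cE$. We claim that
\begin{equation}\label{coef}
f^{N'}=\vartheta(\phi,\Phi);
\end{equation}
compare \cite{GWa}. It suffices to check this at $g'=1$. Integrating first over $m'(N_0)$ and using \eqref{flatip}, we see that the left side depends on $\phi_2$ only through its average on $V_\circ^n$. So we may take $\phi_2\in\cS(V^n_\circ)$ and, by continuity, $\phi_2\in C_c^\infty(V^n_\circ)$. Since $Q$ is submersive along $\tilde X$, Fourier inversion on $\Sym_n$ turns the left side into $\int_{N_0}\int_{\tilde X}\phi(vu)\overline{\phi_2(v)}\theta^{-1}(u)\,dv\,du$. This is the right side.

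On the open cell,
\begin{equation}\label{gram}
f(\uu'(z_1)m'(a)w'\uu'(z_2))=\gamma_V\chi(a)|\det a|^{n+\frac12}\tilde f(z_1,a,z_2),
\end{equation}
where
\begin{equation}\label{FD}
\tilde f(z_1,a,z_2)=\int D(Q_1,M,Q_2)\,\psi(\tr z_1Q_1-\tr\tp aM+\tr z_2Q_2)\,dQ_1\,dM\,dQ_2 .
\end{equation}
Here $D$ is the push-forward of $\overline{\phi_2(v)}\phi(v')$ to $\Sym_{2n}$, in the coordinates $Q_1=Q(v)$, $M=((v_i,v_j'))$, $Q_2=Q(v')$.

(1) Take $\phi_2\in\cS(V^n_\circ)$. The tuples in $\tilde X$ are independent, so $\phi_3(A)=\int_{\tilde X}\phi(vA)\overline{\phi_2(v)}\,dv$ lies in $\cS(\mathfrak b)$, and depends continuously on $\phi$ and $\phi_2$. We have
\begin{equation}\label{thetatorus}
\vartheta(\phi,\Phi)(m'(t))=\chi(t)|\det t|^{n+\frac12}\int_{N_0}\phi_3(ut)\theta^{-1}(u)\,du .
\end{equation}
By \eqref{toric}, $\vartheta(\phi,\Phi)\in\cS'_\chi$. Conversely, by \eqref{lift2}, \eqref{gram} and Lemma \ref{KR}, the lift of any elementary section lies in the span of the coefficients $f$. This span is stable under translations, so \eqref{coef} proves (1).

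(2) Let $f_\sharp$ be given by \eqref{gram} without the factor $\gamma_V\chi(a)$. Then $f_\sharp\in\cE$. For $s=0$ we have seen this. For $s>0$, write $V=V_1\oplus V_2$ with $\dim V_1=2n+1$. Apply the bound for $s=0$ to the integral over $V_1^{2n}$, and integrate it over $V_2^{2n}$. Derivatives under $T\times T$ are functions of the same form.

Let $D'$ be a test function supported on the nondegenerate matrices with $M\in M_n^\circ$. Define $f'_\sharp$ from $D'$ in the same way. It lies in $\cE$ by Lemma \ref{KR}. Put $p=D(S,\cdot,S)$ and $p'=D'(S,\cdot,S)$. Fourier inversion in $z_1,z_2$ and Lemma \ref{jacquet} give
\[\Kl f'_\sharp=\Omega^*\widehat{p'}=\cF\,\Omega p'.\]

Let $\nu_1^{-1}=\uu'(-z_1)m'(u_1)$ and $\nu_2=\uu'(z_2)m'(u_2)$. By Parseval's formula for \eqref{FD}, the function $c(\nu_1,\nu_2)$ attached to $f_\sharp,f'_\sharp$ in Proposition \ref{parseval} is
\[\int D(\tp u_1Q_1u_1,\tp u_1Mu_2,\tp u_2Q_2u_2)\,\overline{D'(Q_1,M,Q_2)}\,\psi(\tr z_1Q_1+\tr z_2Q_2).\]
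Where the determinant is bounded away from zero, $D$ is smooth and decays rapidly with its derivatives, being a push-forward under a submersion. For $M$ in a compact subset of $M_n^\circ$, the entries of $u_1,u_2$ are polynomially bounded in terms of $\tp u_1Mu_2$. So $c$ decays rapidly in $(u_1,u_2,z_1,z_2)$.

We may thus apply Proposition \ref{parseval}(2). The integral over $z_1,z_2$ sets $Q_1=Q_2=S$, and the integral over $u_1,u_2$ then gives
\[\ip{\Omega p,\Omega p'}=\ip{\Kl f_\sharp,\Kl f'_\sharp}=\ip{\Kl f_\sharp,\cF\,\Omega p'}.\]
Here $\Omega p'$ is any test function on $\{t\in T:t_n\ne\pm\frac12\}$. Hence $\Omega p\in L^2$ and $\Kl f_\sharp=\cF\,\Omega p$. Finally,
\[O(\phi^\flat,\Phi)(\xi)=\Omega p(\xi_1,\dots,\xi_{n-1},\xi_n+\epsilon),\]
and $\cF$ turns this translation into multiplication by $e$.
\end{proof}

\section{Matching and the fundamental lemma.}

\subsection{Matching}

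\begin{theorem}\label{matching}
In cases \textup{(A)} and \textup{(B)}, the spaces $\cS(\cZ)$ and $\mu_1\mu_2^{-1}\iota\cF\,\cS(\cZ)$ lie in $L^2(F^n)$, and $\cG$ is an isomorphism $\cS(\cZ)\to\cS(\cW)$. For archimedean $F$ it is a homeomorphism for the quotient topologies.
\end{theorem}

\begin{proof}
In case (B), Proposition \ref{unfold} gives
\begin{equation}\label{caseB}
\cG\,O(\Phi_1,\Phi_2)=O(\cU\Phi_1,\cU\Phi_2),
\end{equation}
and $\cU$ is onto.

In case (A), we have $\mu_1\mu_2^{-1}\circ\iota=\iota\circ\chi$. Propositions \ref{theta} and \ref{mixed} give the equalities of spans
\[\iota\chi\cF\,\cS(\cZ)=\iota\big(e\cdot\Kl\cS'_\chi\big)=O(\cS(X_0,1),\cS_\chi).\]
By Proposition \ref{unfold}, this space lies in $L^2$, and $\cF$ maps it onto $O(\cS_1,\cS_\chi)$. Let $\eta_G$ be the composite of $\eta$ with the spinor norm, so that $\eta_G(m(a))=\eta(a)$. Then $\eta_G\cS_\mu=\cS_{\eta\mu}$, and
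\begin{equation}\label{twist}
O(\eta_G\Psi_1,\eta_G\Psi_2)=\eta_G(w)\cdot\eta\,O(\Psi_1,\Psi_2).
\end{equation}
So $\eta\,O(\cS_1,\cS_\chi)=O(\cS_\eta,\cS_{|\cdot|^s})=\cS(\cW)$.

In both cases $\cG$ is a composite of injective operators. By Proposition \ref{parseval}(1) and the formulas above, $\cG$ and the inclusion of $\cS(\cW)$ are continuous as maps to $L^2$. The closed graph and open mapping theorems give the last statement.
\end{proof}

\subsection{Basic vectors}\label{ssbasic} Now let $F$ be nonarchimedean, with integers $\mathfrak o$ and residue field of odd order $q$. Assume that $\psi$ has conductor $\mathfrak o$, and that $E,\mu_1,\mu_2$ are unramified. Take $K=G(\mathfrak o)$, which has volume $\prod_{i=1}^n\zeta_F(2i)^{-1}$. Hecke algebras consist of bi-invariant measures, acting by right translation.

In case (A), exactly one $V$ has a self-dual lattice. For it $\SO(V)$ is split and $\gamma_V=1$. Let $\Phi^0\in\cS(X)$ be supported on $X(\mathfrak o)$ and equal to $1$ on $\tilde X(\mathfrak o)$. Set
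\[h\star f^0_\cZ=O(h\star\Phi^0,\Phi^0).\]
In case (B), let $\Phi^0_\mu=\varphi^\flat$, where $\varphi\in I_\mu$ equals $1_{M_n(\mathfrak o)}$ on $K$. Set $h\star f^0_\cZ=O(h\star\Phi^0_{\mu_1},\Phi^0_{\bar\mu_2})$.

Define $\Psi^0_\mu\in\cS_\mu$ by
\[\Psi^0_\mu(m(t)k)=\mu(t_1)|t_1|^\kappa\,1_{T^+(\mathfrak o)}(t).\]
Define $\Psi'^0_\mu\in\cS'_\mu$ by the same formula, using the standard lift of $\Sp_{2n}(\mathfrak o)$. Set
\[h\star f^0_\cW=O(h\star\Psi^0_{\mu_1},\Psi^0_{\bar\mu_2}).\]
The symmetric powers of the standard representation of $\Sp_{2n}(\mathbb C)$ are irreducible. By the Casselman--Shalika formula, $\Psi_\mu^0$ is therefore obtained from the standard unramified section by the Hecke series with Satake transform $L(\pi\otimes\mu,\frac12)$. This explains the $L$-value in the introduction.

In terms of Satake transforms, define $h^*$ by
\[\widehat{h^*}(x_1,\dots,x_n)=\hat h(x_1,\dots,x_n,q^{s-\frac12},\dots,q^{\frac32},q^{\frac12}).\]

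\subsection{Fundamental lemma}

\begin{theorem}\label{FL}
For every $h$ in the spherical Hecke algebra of $\SO(V)$,
\[\cG(h\star f^0_\cZ)=\prod_{i=1}^n\frac{\zeta_F(2i)}{\zeta_F(2s+2i)}\cdot h^*\star f^0_\cW .\]
\end{theorem}

\begin{proof}
In \eqref{toric}, $\phi=1_{\mathfrak b(\mathfrak o)}$ gives $k_\phi=1_{\mathfrak o^{2n-1}}$. Hence $\cU\Phi^0_\mu=\Psi^0_\mu$, and case (B) follows from \eqref{caseB}.

In case (A), let $\phi_V$ be the characteristic function of $V(\mathfrak o)^n$. The same computation shows that $\phi_V$ has the same average as the characteristic function of $V^n_\circ(\mathfrak o)$. Thus $\phi_V^\flat=\Phi^0$ on $\tilde X$, and \eqref{thetatorus} gives
\[\vartheta(\phi_V,\Phi^0)=\Vol\tilde X(\mathfrak o)\cdot\Psi'^0_\chi .\]
The stabilizer of a point of $\tilde X$ is an extension of $\SO_{2s+2}$, of discriminant $E$, by a unipotent group. Counting points over the residue field gives
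\[\Vol\tilde X(\mathfrak o)=L(\eta,s+1)\prod_{i=1}^n\zeta_F(2s+2i)^{-1}.\]

For $\phi_{V_0}$, the function $k_\phi$ in \eqref{W} is $1_{\mathfrak o^{2n}}$. In the Iwasawa sum for $\vartheta(\phi_{V_0},\Psi^0_\chi)$, only the terms with $|t_1|\le|t_1'|\le1$ and all other $t_i,t_i'$ units contribute. Summing $\chi(r)|r|$ over the valuations of $r=t_1/t_1'$, we get
\[\vartheta(\phi_{V_0},\Psi^0_\chi)=\Vol(K)\,L(\eta,s+1)\cdot\Psi'^0_\chi .\]
Therefore
\begin{equation}\label{unit}
\vartheta(\phi_V,\Phi^0)=c_s\,\vartheta(\phi_{V_0},\Psi^0_\chi),
\end{equation}
where $c_s$ denotes the constant in the theorem.

We now use the unramified theta correspondence (\cite[Ch.~5]{MVW}, with the parameters given by \cite{Ra,Ku}). It says that $\omega(h)\phi_V=\omega(h')\phi_V$, where $h'$ is the genuine spherical Hecke operator on $G'$ with $\widehat{h'}(x)=\widehat{h^*}(\eta(\varpi)x)$, for $\varpi$ a uniformizer. Applied to $V_0$, it gives $\omega(h')\phi_{V_0}=\omega(\eta_Gh^*)\phi_{V_0}$. Acting by $h'$ on \eqref{unit}, we find
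\[\vartheta(\omega(h)\phi_V,\Phi^0)=c_s\,\vartheta(\omega(\eta_Gh^*)\phi_{V_0},\Psi^0_\chi).\]
Apply $\cF\circ\iota\circ e\Kl$ to both sides. Since $\gamma_V=|2|=1$, Propositions \ref{theta}, \ref{mixed} and \ref{unfold} give
\[\cF\iota\chi\cF(h\star f^0_\cZ)=c_s\,O((\eta_Gh^*)\star\Psi^0_1,\Psi^0_\chi).\]
Multiply by $\eta$ and use \eqref{twist}. The character $\eta_G$ is trivial on $K$, which contains $w$, and $\eta_G\Psi^0_\mu=\Psi^0_{\eta\mu}$. So the right side becomes $c_s\,h^*\star f^0_\cW$.
\end{proof}

\begin{corollary}\label{FS}
Let $F$ be any local field of characteristic zero. The space $\cS(\cZ)$ of case \textup{(A)} with $s=0$ equals the space $\cS(\cZ)$ of case \textup{(B)} with $(\mu_1,\mu_2)=(\eta,1)$, as a space of functions of regular $\xi$. Under the assumptions of \S\ref{ssbasic}, the two functions $h\star f^0_\cZ$ are equal for every $h$.
\end{corollary}

\begin{proof}
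Both cases have the same $\cG$, $\cS(\cW)$ and $f^0_\cW$. Theorems \ref{matching} and \ref{FL} give the equalities almost everywhere, and orbital integrals are continuous on the regular set.
\end{proof}

\begin{thebibliography}{MVW}
\bibitem[BP]{BP} R.~Beuzart-Plessis, \emph{A local trace formula for the Gan--Gross--Prasad conjecture for unitary groups: the archimedean case}, Ast\'erisque 418 (2020).
\bibitem[Fu]{Fu} M.~Furusawa, \emph{On the theta lift from $\SO_{2n+1}$ to $\widetilde{\Sp}_n$}, J. reine angew. Math. 466 (1995).
\bibitem[FMS]{FMS} M.~Furusawa, K.~Martin, J.~Shalika, \emph{On central critical values of the degree four $L$-functions for $\operatorname{GSp}(4)$: the fundamental lemma III}, Mem. Amer. Math. Soc. 225 (2013).
\bibitem[FS]{FS} M.~Furusawa, J.~Shalika, \emph{On central critical values of the degree four $L$-functions for $\operatorname{GSp}(4)$: the fundamental lemma}, Mem. Amer. Math. Soc. 164 (2003).
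\bibitem[GW]{GW} W.~T.~Gan, X.~Wan, \emph{Relative character identities and theta correspondence}, arXiv:1905.13502.
\bibitem[GWa]{GWa} W.~T.~Gan, B.~P.~J.~Wang, \emph{Generalised Whittaker models as instances of relative Langlands duality II}, arXiv:2401.06624.
\bibitem[GZ]{GZ} R.~Gomez, C.-B.~Zhu, \emph{Local theta lifting of generalized Whittaker models associated to nilpotent orbits}, Geom. Funct. Anal. 24 (2014).
\bibitem[J1]{J1} H.~Jacquet, \emph{Sur un r\'esultat de Waldspurger}, Ann. Sci. \'Ecole Norm. Sup. 19 (1986).
\bibitem[J2]{J2} H.~Jacquet, \emph{On the nonvanishing of some $L$-functions}, Proc. Indian Acad. Sci. 97 (1987).
\bibitem[J3]{J3} H.~Jacquet, \emph{Smooth transfer of Kloosterman integrals}, Duke Math. J. 120 (2003).
\bibitem[Ku]{Ku} S.~Kudla, \emph{On the local theta-correspondence}, Invent. Math. 83 (1986).
\bibitem[KR]{KR} S.~Kudla, S.~Rallis, \emph{Ramified degenerate principal series representations for $\Sp(n)$}, Israel J. Math. 78 (1992).
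\bibitem[Li]{Li} Z.~Li, \emph{Fundamental lemma for rank one spherical varieties of classical types}, arXiv:2511.05377.
\bibitem[MR]{MR} Z.~Mao, S.~Rallis, \emph{Jacquet modules of the Weil representations and families of relative trace identities}, Compos. Math. 140 (2004).
\bibitem[MVW]{MVW} C.~M\oe glin, M.-F.~Vign\'eras, J.-L.~Waldspurger, \emph{Correspondances de Howe sur un corps $p$-adique}, Lecture Notes in Math. 1291, Springer, 1987.
\bibitem[Ra]{Ra} S.~Rallis, \emph{Langlands' functoriality and the Weil representation}, Amer. J. Math. 104 (1982).
\bibitem[S1]{S1} Y.~Sakellaridis, \emph{Beyond endoscopy for the relative trace formula I: local theory}, arXiv:1207.5761.
\bibitem[S2]{S2} Y.~Sakellaridis, \emph{Functorial transfer between relative trace formulas in rank one}, Duke Math. J. 170 (2021).
\bibitem[SV]{SV} Y.~Sakellaridis, A.~Venkatesh, \emph{Periods and harmonic analysis on spherical varieties}, Ast\'erisque 396 (2017).
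\bibitem[Wa]{Wa} J.-L.~Waldspurger, \emph{La formule de Plancherel pour les groupes $p$-adiques (d'apr\`es Harish-Chandra)}, J. Inst. Math. Jussieu 2 (2003).
\bibitem[Wal]{Wal} N.~Wallach, \emph{Real reductive groups I, II}, Academic Press, 1988 and 1992.
\end{thebibliography}
\end{document}
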